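\documentclass[11pt, a4paper, twoside]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathbb{H}^{n}}
\newcommand{\Cn}{\mathbb{C}^{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Riesz means on the Heisenberg group]{The Bochner--Riesz conjecture on the Heisenberg group in mixed norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear and bilinear Riesz means of the sublaplacian on the Heisenberg group $\Hn$, of topological dimension $d=2n+1$. We prove that the linear means of every positive order are bounded on $L^{p}_{z}L^{2}_{t}$ if and only if $\frac{2d}{d+1}\leq p\leq \frac{2d}{d-1}$. This is the range of the Bochner--Riesz conjecture on $\R^{d}$. For $p_{1},p_{2}\geq 2$, the bilinear means of every positive order map $L^{p_{1}}_{z}L^{2}_{t}\times L^{p_{2}}_{z}L^{2}_{t}$ into $L^{p}_{z}L^{1}_{t}$, $1/p=1/p_1+1/p_2$, if and only if $p_{1},p_{2}\leq \frac{2d}{d-1}$. As a consequence, the critical index of the linear means on $L^{p}(\Hn)$ is determined to within $\frac{1}{2d}$ for all $p$. The positive results are deduced from the recent local smoothing theorem for the Euclidean wave equation.
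\end{abstract}

\maketitle

\allowdisplaybreaks

\section{Introduction}

The Bochner--Riesz problem comes from the question of how to sum multiple Fourier series and integrals. In its usual form, the Bochner--Riesz conjecture says that the operators $(1+\Delta )_{+}^{\alpha }$ are bounded on $L^{p}(\R^{d})$ for every $\alpha >0$ exactly when
\begin{equation}
\frac{2d}{d+1}\leq p\leq \frac{2d}{d-1}.  \label{range}
\end{equation}
Summing the product of two expansions leads to a bilinear version, which was studied by Bernicot, Grafakos, Song and Yan \cite{Bern}.

On the Heisenberg group $\Hn=\Cn\times \R$ the Laplacian is replaced by the sublaplacian $\LL$. If $f=\int_{0}^{\infty }P_{\tau }f\,d\tau $ is the decomposition of $f$ into eigenfunctions of $\LL$, the linear and the bilinear Riesz means are
\begin{align*}
S^{\alpha }f&=\int_{0}^{\infty }(1-\tau )_{+}^{\alpha }P_{\tau }f\,d\tau ,\\
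S^{\alpha }(f,g)&=\int_{0}^{\infty }\int_{0}^{\infty }(1-\tau _{1}-\tau _{2})_{+}^{\alpha }P_{\tau _{1}}f\,P_{\tau _{2}}g\,d\tau _{1}d\tau _{2}.
\end{align*}
Let $d=2n+1$. Mauceri \cite{Mauc} proved that the linear means are bounded on $L^{p}(\Hn)$ for $\alpha >d|\frac{1}{p}-\frac{1}{2}|$. The multiplier theorem of M\"{u}ller and Stein \cite{MS} and Hebisch \cite{Heb} lowers the factor $d$ to $d-1$. Recently M\"{u}ller, Niedorf, Seeger and Stovall \cite{MNSS} reached the Euclidean index $d|\frac{1}{p}-\frac{1}{2}|-\frac{1}{2}$ for $\max (p,p^{\prime })\geq \frac{2(d+1)}{d-2}$. By a result of Martini (see \cite{MNSS}), no smaller index is possible for any $p$. The bilinear means were introduced by Liu and Wang \cite{LW}. For $p_{1},p_{2}\geq 2$ and $1/p=1/p_{1}+1/p_{2}\geq 1/2$ they proved $L^{p_{1}}\times L^{p_{2}}\rightarrow L^{p}$ boundedness when $\alpha >d(1-\frac{1}{p})$. Their results have been improved and extended to M\'{e}tivier groups by Bagchi, Molla and Singh \cite{BMS} and by Singh \cite{Singh}.

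None of these results gives means of arbitrarily small order for an exponent other than $2$. For instance, interpolation with \cite{MNSS} requires $\alpha >\frac{2d-1}{3}|\frac{1}{p}-\frac{1}{2}|$ near $p=2$. In this article we solve the problem of arbitrarily small order, for all $n$, in the spaces $L^{p}_{z}L^{2}_{t}$. Mixed norms have been part of the subject since M\"{u}ller showed that the Stein--Tomas theorem fails on $L^{p}(\Hn)$ and survives in mixed norms \cite{Mull}, and used such norms to estimate Riesz means \cite{Mull2}. For the linear means the answer is exactly the range (\ref{range}). For the bilinear means with $p_{1},p_{2}\geq 2$, it is that both exponents lie in that range.

On the Lebesgue spaces with these exponents we deduce boundedness for $\alpha >|\frac{1}{p}-\frac{1}{2}|$ in the linear case and for $\alpha >1-\frac{1}{p}$ in the bilinear case. Thus the dimension disappears from the conditions above. We do not claim that these two conditions are sharp, and the exact index on $L^{p}(\Hn)$ near $p=2$ is not determined here.

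The proof rests on three observations. First, the Fourier transform in $t$ turns $\LL$ into a family of twisted Laplacians $L_{\lambda }$, whose Schr\"{o}dinger groups have different periods. Inside a square function in both time and $\lambda $, each group may be run at its own speed, so all the periods can be made equal. Second, after this is done, a single change of variables in $z$ converts all these groups into free Schr\"{o}dinger groups on $\R^{2n}$, with masses proportional to $\lambda $. Taken together, the different masses form a solution of the wave equation in $d$ space dimensions. We can then use the local smoothing theorem proved by OpenAI \cite{OAI, XW}, which we quote as Theorem A. Third, the counterexample is built from eigenfunctions concentrated on circles of many different radii. The radius is the extra parameter which makes the dimension $2n+1$ appear in place of $2n$.

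Several ingredients are known. The change of variables is the lens transform \cite{Nied, Tao2}. The passage from the cone to the paraboloid by rescaling is standard (cf. \cite{Tao}). Square functions of propagators are used for linear Riesz means in \cite{LRS, MNSS}. Jeong, Lee and Vargas \cite{JLV} estimated the Euclidean bilinear means by a product of square functions.

The plan is as follows. Section 2 fixes the notation and states the main theorem. Section 3 contains a pointwise estimate for the kernel of the propagator. The mixed norm bounds are proved in Section 4, the Lebesgue bounds in Section 5, and the necessary conditions in Section 6. The vector-valued form of local smoothing is derived in the Appendix.

\section{Preliminaries}

We follow the conventions of \cite{Thang}, where the basic facts below can be found. The group law of $\Hn$ is
\begin{equation*}
(z,t)(w,u)=\Big(z+w,\ t+u+\frac{1}{2}\im (z\cdot \overline{w})\Big),
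\end{equation*}
and $(f\ast g)(x)=\int f(xy^{-1})g(y)\,dy$. The sublaplacian is the left invariant operator
\begin{equation*}
\LL=-\sum_{j=1}^{n}\Big[\Big(\partial _{x_{j}}+\frac{1}{2}y_{j}\partial _{t}\Big)^{2}+\Big(\partial _{y_{j}}-\frac{1}{2}x_{j}\partial _{t}\Big)^{2}\Big].
\end{equation*}
Put $f^{\lambda }(z)=\int e^{i\lambda t}f(z,t)\,dt$. Then $(\LL f)^{\lambda }=L_{\lambda }f^{\lambda }$, where
\begin{equation}
L_{\lambda }=-\Delta +\frac{\lambda ^{2}}{4}|z|^{2}+\lambda J,\qquad J=-i\sum_{j=1}^{n}(x_{j}\partial _{y_{j}}-y_{j}\partial _{x_{j}}).  \label{twisted}
\end{equation}
For $\lambda \neq 0$ the eigenvalues of $L_{\lambda }$ are $(2k+n)|\lambda |$, $k=0,1,\dots $. The eigenprojections are twisted convolutions with $(2\pi )^{-n}|\lambda |^{n}\varphi _{k}^{\lambda }$. Here the Laguerre functions $\varphi _{k}^{\lambda }$ are mutually orthogonal and
\begin{equation}
\Vert \varphi _{k}^{\lambda }\Vert _{2}^{2}\leq C|\lambda |^{-n}(2k+n)^{n-1}.  \label{laguerre}
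\end{equation}
Collecting the terms with $(2k+n)|\lambda |=\tau $ gives $f=\int_{0}^{\infty }P_{\tau }f\,d\tau $, with $\Vert P_{\tau }f\Vert _{\infty }\leq C\tau ^{n}\Vert f\Vert _{1}$. Note that $P_{\tau }f$ involves only $|\lambda |\leq \tau $.

For $\re \zeta >0$, Mehler's formula reads
\begin{equation}
e^{-\zeta L_{\lambda }}F(z)=\int_{\Cn}q_{\zeta }^{\lambda }(z-w)e^{-\frac{i}{2}\lambda \im (z\cdot \overline{w})}F(w)\,dw,  \label{mehler}
\end{equation}
where
\begin{equation*}
q_{\zeta }^{\lambda }(z)=(4\pi )^{-n}a^{n}e^{-b|z|^{2}/4},\qquad a=\frac{\lambda }{\sinh \lambda \zeta },\qquad b=\lambda \coth \lambda \zeta .
\end{equation*}
The operator $J$ commutes with the harmonic oscillator in (\ref{twisted}), and $e^{-i\theta J}F(z)=F(e^{-i\theta }z)$. Hence the lens transform for the oscillator \cite{Nied, Tao2} gives, for $|\lambda s|<\pi /2$,
\begin{equation}
e^{-isL_{\lambda }}F(z)=\frac{e^{-\frac{i}{4}\lambda \tan (\lambda s)|z|^{2}}}{(\cos \lambda s)^{n}}\Big(e^{i\frac{\tan \lambda s}{\lambda }\Delta }F\Big)\big((1-i\tan \lambda s)z\big).  \label{lens}
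\end{equation}

We write $L^{(p,r)}$ for the space with norm
\begin{equation*}
\Vert f\Vert _{(p,r)}=\Big(\int_{\Cn}\Big(\int_{\R}|f(z,t)|^{r}\,dt\Big)^{p/r}dz\Big)^{1/p}.
\end{equation*}
Left translations preserve these norms. An operator is called bounded if the corresponding inequality holds for Schwartz functions. Let $S_{\rho }^{\alpha }$ denote the means with $(1-\tau /\rho )_{+}^{\alpha }$ in place of $(1-\tau )_{+}^{\alpha }$, where $\tau =\tau _{1}+\tau _{2}$ in the bilinear case. By the dilations $(z,t)\mapsto (rz,r^{2}t)$, all the operator norms of $S_{\rho }^{\alpha }$ considered below are independent of $\rho >0$. Set
\begin{equation*}
p_{\ast }=\frac{2d}{d-1}=\frac{d}{n}=2+\frac{1}{n}.
\end{equation*}

The one deep result that we quote is the Euclidean local smoothing theorem. It is due to OpenAI. See \cite{OAI} for $d=3$, and the exposition \cite{XW} for general $d$.

\begin{theoremA}
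Let $d\geq 3$ and $p=\frac{2d}{d-1}$. For every $\eps >0$,
\begin{equation*}
\big\Vert e^{i\sigma \sqrt{-\Delta }}g\big\Vert _{L^{p}(\R^{d}\times \lbrack 1,2])}\leq C_{\eps }\Vert (1-\Delta )^{\eps /2}g\Vert _{L^{p}(\R^{d})}.
\end{equation*}
\end{theoremA}

To state the Lebesgue bounds, define
\begin{equation*}
\beta (p)=
\begin{cases}
\frac{1}{2}-\frac{1}{p}, & 2\leq p\leq p_{\ast },\\[3pt]
d\big(\frac{1}{2}-\frac{1}{p}\big)-\frac{1}{2}+\frac{1}{(d-1)p}, & p_{\ast }\leq p\leq \infty .
\end{cases}
\end{equation*}

\begin{maintheorem}
Let $n\geq 1$ and $d=2n+1$.

(1) (linear means) Let $1\leq p\leq \infty $. Then $S^{\alpha }$ is bounded on $L^{(p,2)}$ for every $\alpha >0$ if and only if $\frac{2d}{d+1}\leq p\leq \frac{2d}{d-1}$.

(2) (bilinear means) Let $2\leq p_{1},p_{2}\leq \infty $ and $1/p=1/p_{1}+1/p_{2}$. Then $S^{\alpha }$ is bounded from $L^{(p_{1},2)}\times L^{(p_{2},2)}$ into $L^{(p,1)}$ for every $\alpha >0$ if and only if $p_{1},p_{2}\leq \frac{2d}{d-1}$.

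(3) (Lebesgue spaces) If $2\leq p\leq \infty $ and $\alpha >\beta (p)$, the linear means are bounded on $L^{p}(\Hn)$ and on $L^{p^{\prime }}(\Hn)$. If $2\leq p_{1},p_{2}\leq \infty $, $1/p=1/p_{1}+1/p_{2}$ and $\alpha >\beta (p_{1})+\beta (p_{2})$, the bilinear means are bounded from $L^{p_{1}}(\Hn)\times L^{p_{2}}(\Hn)$ into $L^{p}(\Hn)$.
\end{maintheorem}

For every $p\geq 2$, the number $\beta (p)$ exceeds the known lower bound $\max \{0,d(\frac{1}{2}-\frac{1}{p})-\frac{1}{2}\}$ by at most $\frac{1}{2d}$. The ``only if'' statements do not use Theorem A.

\section{Pointwise estimate for the kernel}

Fix $\psi \in C_{0}^{\infty }(-4,4)$ with $0\leq \psi \leq 1$ and $\psi =1$ on $[-2,2]$. For $s\in \R$ define the damped propagator $U_{s}$ by
\begin{equation*}
(U_{s}f)^{\lambda }=\psi (\lambda )e^{-(1+is)L_{\lambda }}f^{\lambda }.
\end{equation*}
Throughout, $R\geq 1$ is a power of $2$. We split $\psi =\sum_{K}\psi _{K}$, where $K$ runs over $1,2,4,\dots ,R$ and
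\begin{equation*}
\psi _{K}(\lambda )=\psi (K\lambda )-\psi (2K\lambda )\quad (K<R),\qquad \psi _{R}(\lambda )=\psi (R\lambda ).
\end{equation*}
On the support of $\psi _{K}$ we have $|\lambda |\leq 4/K$, and also $|\lambda |\geq 1/K$ if $K<R$. Then $U_{s}f=\sum_{K}f\ast k_{s,K}$, where
\begin{equation*}
k_{s,K}(z,t)=\frac{1}{2\pi }\int_{\R}e^{-i\lambda t}\psi _{K}(\lambda )q_{1+is}^{\lambda }(z)\,d\lambda .
\end{equation*}
Let $\zeta =1+is$ and let $\lambda $ be real with $|\lambda |\leq 4$. Since $|\sinh \lambda \zeta |^{2}=\sinh ^{2}\lambda +\sin ^{2}\lambda s$, the coefficients in Mehler's formula satisfy
\begin{equation}
1\leq |a|^{-2}\leq C+\min (s^{2},\lambda ^{-2}),\qquad \re b=|a|^{2}\,\frac{\sinh \lambda \cosh \lambda }{\lambda }\geq |a|^{2}.  \label{ab}
\end{equation}
In particular,
\begin{equation}
|q_{1+is}^{\lambda }(z)|\leq e^{-c|z|^{2}/R^{2}}\qquad \text{if }\min (|s|,|\lambda |^{-1})\leq 4R.  \label{gauss}
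\end{equation}

\begin{theorem}
\label{kernel} For $|s|\leq R$ and every $N\geq 0$,
\begin{equation*}
|k_{s,K}(z,t)|\leq C_{N}\,e^{-c|z|^{2}/K^{2}}\Big(1+\frac{|t|}{KR}\Big)^{-N}.
\end{equation*}
\end{theorem}

\begin{proof}
Fix $\lambda _{0}\in \operatorname{supp}\psi _{K}$, and consider complex $\lambda $ in the disc $|\lambda -\lambda _{0}|\leq c_{0}/(KR)$, with $c_{0}$ small. Put $\omega =\lambda \zeta $, so that $|\re \omega |\leq 5$. We have
\begin{equation*}
\partial _{\lambda }\frac{1}{a}=\frac{\omega \cosh \omega -\sinh \omega }{\lambda ^{2}},\qquad \partial _{\lambda }b=a^{2}\,\frac{\sinh \omega \cosh \omega -\omega }{\lambda ^{2}}.
\end{equation*}
Both numerators are $O(\min (|\omega |,|\omega |^{3}))$. So both fractions are bounded by
\begin{equation*}
C\min \big(R/|\lambda |,\ |\lambda |R^{3}\big)\leq CKR.
\end{equation*}
Hence $1/a$ varies by at most $Cc_{0}$ on the disc. By (\ref{ab}), $|a(\lambda )|$ is therefore comparable to $|a(\lambda _{0})|\in \lbrack c/K,1]$. It follows that $b$ varies by at most $Cc_{0}|a(\lambda _{0})|^{2}$, and so $\re b\geq \frac{1}{2}|a(\lambda _{0})|^{2}$. Thus $|q_{\zeta }^{\lambda }(z)|\leq Ce^{-c|z|^{2}/K^{2}}$ on the disc. Cauchy's estimates give
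\begin{equation}
|\partial _{\lambda }^{N}q_{\zeta }^{\lambda }(z)|\leq C_{N}(KR)^{N}e^{-c|z|^{2}/K^{2}},\qquad \lambda \in \operatorname{supp}\psi _{K}.  \label{cauchy}
\end{equation}
The theorem follows by integrating by parts in $\lambda $.
\end{proof}

Theorem \ref{kernel} allows us to test operators at a single value of $\lambda $. Fix a real $h\in \mathscr{S}(\R)$ with $\Vert h\Vert _{2}=1$ and $\operatorname{supp}\widehat{h}\subset \lbrack -\frac{1}{2},\frac{1}{2}]$. Put $h_{M}(t)=M^{-1/2}h(t/M)$.

\begin{corollary}
\label{test} Let $F\in \mathscr{S}(\Cn)$, $|\lambda |\leq 2$ and $1\leq p\leq \infty $. Then
\begin{equation*}
\big\Vert U_{s}(h_{M}e^{-i\lambda t}F)-h_{M}e^{-i\lambda t}e^{-(1+is)L_{\lambda }}F\big\Vert _{(p,2)}\leq C_{F}(1+|s|)^{C}M^{-1}.
\end{equation*}
\end{corollary}

\begin{proof}
Let $k_{s}$ be the kernel of $U_{s}$, and put $u^{\prime }=u+\frac{1}{2}\im (z\cdot \overline{w})$. The difference in question is
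\begin{equation*}
\int_{\Hn}\big(h_{M}(t-u^{\prime })-h_{M}(t)\big)e^{-i\lambda (t-u^{\prime })}F(z-w)k_{s}(w,u)\,dwdu.
\end{equation*}
Now $\Vert h_{M}(\cdot -u^{\prime })-h_{M}\Vert _{2}\leq C|u^{\prime }|/M$ and $|u^{\prime }|\leq |u|+|z-w||w|$. Apply Minkowski's inequality and Theorem \ref{kernel} with $R$ comparable to $1+|s|$.
\end{proof}

\section{Boundedness of $S^{\alpha }$ in mixed norms}

Define the square function
\begin{equation*}
\G_{R}f(x)=\Big(\frac{1}{R}\int_{-R}^{R}|U_{s}f(x)|^{2}\,ds\Big)^{1/2}.
\end{equation*}
Suppose that $m$ vanishes on $[2,\infty )$ and that $m(\tau )=\int \widetilde{m}(s)e^{-(1+is)\tau }\,ds$ with $\widetilde{m}\in L^{1}(\R)$. Let $T_{m}$ be the bilinear operator with multiplier $m(\tau _{1}+\tau _{2})$. The cutoff $\psi $ has no effect on $P_{\tau }f$ for $\tau \leq 2$. So Fubini's theorem gives
\begin{equation}
m(\LL)f=\int_{\R}\widetilde{m}(s)U_{s}f\,ds,\qquad T_{m}(f,g)=\int_{\R}\widetilde{m}(s)\,U_{s}f\,U_{s}g\,ds.  \label{rep}
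\end{equation}
For $\alpha >0$ we have
\begin{equation*}
(1-\tau )_{+}^{\alpha }=\frac{\Gamma (\alpha +1)}{2\pi }\int_{\R}\frac{e^{(1+is)(1-\tau )}}{(1+is)^{\alpha +1}}\,ds.
\end{equation*}
Splitting the integrals in (\ref{rep}) dyadically and using the Cauchy--Schwarz inequality, we get the pointwise bounds
\begin{equation}
|S^{\alpha }f|\leq C\sum_{j=0}^{\infty }2^{-j\alpha }\G_{2^{j}}f,\qquad |S^{\alpha }(f,g)|\leq C\sum_{j=0}^{\infty }2^{-j\alpha }\,\G_{2^{j}}f\,\G_{2^{j}}g.  \label{dom}
\end{equation}

We estimate $\G_{R}$ by means of the following consequence of Theorem A, which is proved in the Appendix. Let $I\subset \R$ be an interval, let $\HH=L^{2}(I)$, and let $\nu :I\rightarrow \lbrack 1,2]$ be measurable. For an $\HH$-valued function $F=(F_{\lambda })_{\lambda \in I}$ on $\Cn$ put
\begin{equation*}
V_{\sigma }F=\big(e^{i\sigma \Delta /\nu (\lambda )}F_{\lambda }\big)_{\lambda \in I}.
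\end{equation*}

\begin{lemma}
\label{vector} Let $p=p_{\ast }$, $\eps >0$ and $T,\Lambda \geq 1$. Then
\begin{equation*}
\Big(\frac{1}{T}\int_{-T}^{T}\Vert V_{\sigma }F\Vert _{L^{p}(\HH)}^{p}\,d\sigma \Big)^{1/p}\leq C_{\eps }(T\Lambda )^{\eps }\big(\Vert F\Vert _{L^{p}(\HH)}+\Lambda ^{-2}\Vert \Delta F\Vert _{L^{p}(\HH)}\big),
\end{equation*}
where $C_{\eps }$ does not depend on $I$ or $\nu $.
\end{lemma}

\begin{theorem}
\label{mixed} For $2\leq p\leq p_{\ast }$ and $\eps >0$,
\begin{equation*}
\Vert \G_{R}f\Vert _{(p,2)}\leq C_{\eps }R^{\eps }\Vert f\Vert _{(p,2)}.
\end{equation*}
The same holds if $\psi $ is replaced by any of the functions $\psi _{K}$.
\end{theorem}

\begin{proof}
The case $p=2$ follows from the spectral theorem. By interpolation it suffices to treat $p=p_{\ast }$. Thus $np=2n+1$. For $I\subset \lbrack -4,4]$ put
\begin{equation*}
G_{I}f(z)=\Big(\int_{I}\frac{1}{R}\int_{-R}^{R}\big|e^{-(1+is)L_{\lambda }}f^{\lambda }(z)\big|^{2}\,dsd\lambda \Big)^{1/2}.
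\end{equation*}
By Plancherel's theorem in $t$, both assertions follow from the corresponding bound for $G_{[-4,4]}f$ in $L^{p}(\Cn)$.

We first localize. Let $B\subset \Cn$ be a ball of radius $R^{2}$. By (\ref{mehler}), (\ref{gauss}) and Minkowski's inequality, the part of $f$ outside $2B\times \R$ contributes at most
\begin{equation*}
C\int_{|z-w|\geq R^{2}}e^{-c|z-w|^{2}/R^{2}}\Vert f(w,\cdot )\Vert _{2}\,dw
\end{equation*}
at a point $z\in B$. This is a convolution with a kernel whose $L^{1}$ norm is bounded uniformly in $R$. Cover $\Cn$ by such balls with bounded overlap, and use left translation invariance. It remains to prove
\begin{equation}
\Vert G_{I}f\Vert _{L^{p}(|z|\leq R^{2})}\leq C_{\eps }R^{\eps }\Vert f\Vert _{(p,2)}  \label{local}
\end{equation}
for $I=[-4,4]$ and for $f$ supported in $|z|\leq 2R^{2}$. We normalize $\Vert f\Vert _{(p,2)}=1$. Put $A=4n+4$. We split $[-4,4]$ into $[-R^{-A},R^{-A}]$ and $O(1+\log R)$ dyadic intervals, and prove (\ref{local}) for each piece.

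Let $I=[-R^{-A},R^{-A}]$. By (\ref{cauchy}) with $K=R$, the kernel in (\ref{mehler}) differs from its value at $\lambda =0$ by $O(R^{4-A})$ when $|z|,|w|\leq 2R^{2}$ and $|s|\leq R$. This difference contributes $O(R^{4-A+4n})=O(1)$ to (\ref{local}). What remains is $e^{is\Delta }e^{\Delta }f^{\lambda }$. It is estimated by H\"{o}lder's inequality in $s$ and Lemma \ref{vector} with $\nu =1$, $T=R$ and $\Lambda =1$.

Now let $I=\pm \lbrack \frac{1}{K},\frac{2}{K}]$ with $\frac{1}{2}\leq K\leq R^{A}$. Put $\nu (\lambda )=K|\lambda |$ and $F_{\lambda }=e^{-L_{\lambda }}f^{\lambda }$. Since $|\lambda w|\leq 8R^{2}$ on the support of $f^{\lambda }$, differentiating (\ref{mehler}) gives
\begin{equation*}
|F_{\lambda }(z)|+R^{-4}|\Delta F_{\lambda }(z)|\leq C\int_{\Cn}e^{-c|z-w|^{2}}|f^{\lambda }(w)|\,dw.
\end{equation*}
Lemma \ref{vector} with $\Lambda =R^{2}$ therefore yields
\begin{equation}
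\frac{1}{T}\int_{-T}^{T}\Vert V_{\sigma }F\Vert _{L^{p}(\HH)}^{p}\,d\sigma \leq C_{\eps }R^{\eps },\qquad 1\leq T\leq 4R^{A}.  \label{free}
\end{equation}

For each $\lambda $ separately, substitute $\theta =|\lambda |s$ in the inner integral of $G_{I}f$, and set
\begin{equation*}
W_{\theta }=\big(e^{-i\theta L_{\lambda }/|\lambda |}F_{\lambda }\big)_{\lambda \in I}.
\end{equation*}
The eigenvalues of $L_{\lambda }/|\lambda |$ are $2k+n$, so $W_{\theta +\pi }=(-1)^{n}W_{\theta }$. Let $\Theta =2R/K$ if $K\geq 4R$, and $\Theta =\pi /2$ otherwise. In both cases
\begin{equation*}
G_{I}f(z)^{2}\leq \frac{C}{\Theta }\int_{-\Theta }^{\Theta }\Vert W_{\theta }(z)\Vert _{\HH}^{2}\,d\theta .
\end{equation*}
By H\"{o}lder's inequality,
\begin{equation}
\Vert G_{I}f\Vert _{p}^{p}\leq \frac{C}{\Theta }\int_{-\Theta }^{\Theta }\Vert W_{\theta }\Vert _{L^{p}(\HH)}^{p}\,d\theta .  \label{angle}
\end{equation}
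We apply (\ref{lens}). For fixed $\theta $ the substitution there is $z\mapsto (1\mp i\tan \theta )z$, which is the same for all $\lambda \in I$. With $\sigma =K\tan \theta $ we obtain
\begin{equation*}
\Vert W_{\theta }\Vert _{L^{p}(\HH)}^{p}=(\cos \theta )^{2n-np}\Vert V_{\sigma }F\Vert _{L^{p}(\HH)}^{p}.
\end{equation*}
Since $2n-np=-1$ and $d\theta =K^{-1}\cos ^{2}\theta \,d\sigma $, this becomes
\begin{equation}
\Vert W_{\theta }\Vert _{L^{p}(\HH)}^{p}\,d\theta =\Vert V_{\sigma }F\Vert _{L^{p}(\HH)}^{p}\,\frac{d\sigma }{\sqrt{K^{2}+\sigma ^{2}}}.  \label{change}
\end{equation}

If $K\geq 4R$, then $|\theta |\leq \Theta $ implies $|\sigma |\leq 4R$, and $K\Theta =2R$. So (\ref{local}) follows from (\ref{angle}), (\ref{change}) and (\ref{free}) with $T=4R$.

If $K<4R$, we sum (\ref{free}) over dyadic $T$. This shows that the angles with $|\sigma |\leq R^{A}$ contribute at most $C_{\eps }R^{\eps }(1+\log R)$ to (\ref{angle}). The remaining angles have measure $O(R^{1-A})$. For these we use $\Vert W_{\theta }\Vert _{L^{p}(\HH)}\leq CR^{2n}$, which follows from (\ref{gauss}) because $|\lambda |^{-1}\leq 4R$. They contribute $O(R^{1-A+2np})=O(R^{-1})$. This proves (\ref{local}) and the theorem.
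\end{proof}

The positive parts of (1) and (2) in the Main Theorem now follow from (\ref{dom}) and Theorem \ref{mixed} with $\eps <\alpha /2$. In (1) we use duality for $p<2$. In (2) we use H\"{o}lder's inequality $\Vert fg\Vert _{(p,1)}\leq \Vert f\Vert _{(p_{1},2)}\Vert g\Vert _{(p_{2},2)}$.

Theorem \ref{mixed} also applies to general multipliers and to special Hermite expansions. Let $L_{\gamma }^{2}$ be the Sobolev space of order $\gamma $ on $\R$.

\begin{corollary}
\label{mult} Let $p$ satisfy (\ref{range}), let $\gamma >\frac{1}{2}$, and let $m\in L_{\gamma }^{2}$ be supported in $[-1,\frac{3}{2}]$. Then
\begin{equation*}
\Vert m(\LL)f\Vert _{(p,2)}\leq C\Vert m\Vert _{L_{\gamma }^{2}}\Vert f\Vert _{(p,2)},\qquad \sup_{\lambda \in \R}\Vert m(L_{\lambda })F\Vert _{p}\leq C\Vert m\Vert _{L_{\gamma }^{2}}\Vert F\Vert _{p}.
\end{equation*}
In particular, for every $\alpha >0$ the special Hermite means $(1-L_{1}/\rho )_{+}^{\alpha }$ are bounded on $L^{p}(\Cn)$ uniformly in $\rho >0$.
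\end{corollary}

\begin{proof}
By duality and approximation we may take $p\geq 2$ and $m\in C_{0}^{\infty }(-2,2)$. Then $\widetilde{m}$ is a Schwartz function and $\Vert (1+|s|)^{\gamma }\widetilde{m}\Vert _{2}\leq C\Vert m\Vert _{L_{\gamma }^{2}}$. By (\ref{rep}),
\begin{equation*}
|m(\LL)f|\leq C\Vert m\Vert _{L_{\gamma }^{2}}\sum_{j=0}^{\infty }2^{j(\frac{1}{2}-\gamma )}\G_{2^{j}}f,
\end{equation*}
which gives the first bound. For $|\lambda |\leq 2$ the second follows by taking $f=h_{M}e^{-i\lambda t}F$ and letting $M\rightarrow \infty $ in Corollary \ref{test}. For $|\lambda |>2$ we have $m(L_{\lambda })=0$. Finally, $L_{1}/\rho $ is conjugate to $L_{1/\rho }$ by a dilation, and $(1-\tau )_{+}^{\alpha }$ is locally in $L_{\gamma }^{2}$ for $\gamma <\alpha +\frac{1}{2}$.
\end{proof}

Riesz means of special Hermite expansions were studied in \cite{LR, JLR}, and for $n=1$ a larger range is known \cite{JLR}. The case $\lambda =0$ of Corollary \ref{mult} contains the boundedness of the Euclidean means of every positive order on $L^{p_{\ast }}(\R^{2n})$. This explains why a deep Euclidean input is needed.

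\section{Boundedness of $S^{\alpha }$ on Lebesgue spaces}

In this section we estimate $\G_{R}$ on $L^{p}(\Hn)$ at two particular points and then interpolate. Let $\G_{R,K}$ be the square function defined with $\psi _{K}$ in place of $\psi $. There are $1+\log _{2}R$ values of $K$, so it suffices to estimate each $\G_{R,K}$. For $\eps >0$ put
\begin{equation*}
D=\{|z|\leq KR^{\eps },\ |t|\leq KR^{1+2\eps }\},\qquad k^{\ast }=\chi _{D^{c}}\sup_{|s|\leq R}|k_{s,K}|.
\end{equation*}
Theorem \ref{kernel} gives $\Vert k^{\ast }\Vert _{1}\leq C_{\eps }$.

\subsection{The point $p=p_{\ast }$}

\begin{theorem}
\label{critical} For every $\eps >0$ we have $\Vert \G_{R}f\Vert _{p_{\ast }}\leq C_{\eps }R^{\frac{1}{2d}+\eps }\Vert f\Vert _{p_{\ast }}$.
\end{theorem}

\begin{proof}
Let $p=p_{\ast }$, so that $\frac{1}{2}-\frac{1}{p}=\frac{1}{2d}$. Since $K\leq R$, the set $DD^{-1}$ is contained in
\begin{equation*}
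D^{\ast }=\{|z|\leq 2KR^{\eps },\ |t|\leq 3KR^{1+2\eps }\}.
\end{equation*}
Hence, for every $y\in \Hn$,
\begin{equation}
\G_{R,K}f\leq \G_{R,K}(f\chi _{yD^{\ast }})+2\,|f|\ast k^{\ast }\qquad \text{on }yD.  \label{box}
\end{equation}
The functions $g\ast k_{s,K}$ have frequencies $|\lambda |\leq 4/K$ in $t$. Suppose that $g$ is supported in $D^{\ast }$. We apply in turn Bernstein's inequality in $t$ for Hilbert space valued functions, Theorem \ref{mixed}, and H\"{o}lder's inequality in $t$:
\begin{align*}
\Vert \G_{R,K}g\Vert _{p}&\leq CK^{-\frac{1}{2d}}\Vert \G_{R,K}g\Vert _{(p,2)}\leq CK^{-\frac{1}{2d}}R^{\eps }\Vert g\Vert _{(p,2)}\\
&\leq CK^{-\frac{1}{2d}}R^{\eps }(KR^{1+2\eps })^{\frac{1}{2d}}\Vert g\Vert _{p}\leq CR^{\frac{1}{2d}+2\eps }\Vert g\Vert _{p}.
\end{align*}
By left invariance the same bound holds for $g=f\chi _{yD^{\ast }}$. Integrate the $p$-th power of (\ref{box}) over $yD$, and then over $y\in \Hn$. Since $|D^{\ast }|\leq C|D|$, the theorem follows.
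\end{proof}

\subsection{The point $p=\infty $}

The next estimate is a form of the theorem of \cite{MS, Heb}. We include the short proof.

\begin{theorem}
\label{infty} For every $\eps >0$ we have $\Vert \G_{R}f\Vert _{\infty }\leq C_{\eps }R^{n+\eps }\Vert f\Vert _{\infty }$.
\end{theorem}

\begin{proof}
By duality in $s$, it suffices to bound the $L^{1}$ norm of
\begin{equation*}
k=\frac{1}{R}\int_{-R}^{R}\eta (s)k_{s,K}\,ds,\qquad \text{where }\frac{1}{R}\int_{-R}^{R}|\eta (s)|^{2}\,ds=1.
\end{equation*}
Put $m(\tau )=R^{-1}\int_{-R}^{R}\eta (s)e^{-(1+is)\tau }\,ds$, so that $\int_{\R}|e^{\tau }m(\tau )|^{2}\,d\tau =2\pi /R$. By Plancherel's theorem in $t$ and (\ref{laguerre}),
\begin{align*}
\Vert k\Vert _{2}^{2}&\leq C\sum_{l=0}^{\infty }(2l+n)^{n-1}\int_{0}^{4/K}|m((2l+n)\lambda )|^{2}\lambda ^{n}\,d\lambda \\
&=C\int_{0}^{\infty }|m(\tau )|^{2}\tau ^{n}\sum_{2l+n\geq K\tau /4}(2l+n)^{-2}\,d\tau \leq \frac{C}{KR}.
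\end{align*}
Therefore $\Vert k\Vert _{1}\leq |D|^{1/2}\Vert k\Vert _{2}+2\Vert k^{\ast }\Vert _{1}\leq C_{\eps }K^{n}R^{(n+1)\eps }$, and $K\leq R$.
\end{proof}

Interpolating between the $L^{2}$ bound, Theorem \ref{critical} and Theorem \ref{infty}, we get
\begin{equation*}
\Vert \G_{R}f\Vert _{p}\leq C_{\eps }R^{\beta (p)+\eps }\Vert f\Vert _{p},\qquad 2\leq p\leq \infty .
\end{equation*}
Part (3) of the Main Theorem follows from (\ref{dom}), H\"{o}lder's inequality and duality.

\section{Necessary conditions}

The number $n-d/q$ is positive exactly when $q>p_{\ast }$. The linear means are self-adjoint and the bilinear means are symmetric. So the following theorem gives the ``only if'' statements in (1) and (2).

\begin{theorem}
\label{necessary} Let $2\leq q\leq \infty $ and $\alpha >0$. Suppose that one of the following holds.

(i) The linear means $S^{\alpha }$ are bounded on $L^{(q,2)}$.

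(ii) The bilinear means $S^{\alpha }$ are bounded from $L^{(p_{1},2)}\times L^{(q,2)}$ into $L^{(p,1)}$ for some $2\leq p_{1}\leq \infty $, where $1/p=1/p_{1}+1/q$.

Then $\alpha \geq \frac{1}{4}\big(n-\frac{d}{q}\big)$.
\end{theorem}

\begin{proof}
Let $R$ be large. Choose $\varphi \in C_{0}^{\infty }(-1,1)$ with $\varphi =1$ on $[-\frac{1}{2},\frac{1}{2}]$, and put $m(\tau )=\varphi (10R(1-\tau ))$. We can write $\varphi (y)=\int (y-u)_{+}^{\alpha }\varphi _{\alpha }(u)\,du$, where $\varphi _{\alpha }$ is a multiple of the Riemann--Liouville derivative of $\varphi $ of order $\alpha +1$. The function $\varphi _{\alpha }$ is integrable and supported in $[-1,\infty )$. Hence
\begin{equation*}
m(\tau )=(10R)^{\alpha }\int \Big(1-\frac{u}{10R}-\tau \Big)_{+}^{\alpha }\varphi _{\alpha }(u)\,du.
\end{equation*}
For $\tau \geq 0$ this is a superposition of the multipliers of $\rho ^{\alpha }S_{\rho }^{\alpha }$ with $0<\rho \leq 2$. By Minkowski's inequality, the operator $m(\LL)$ in case (i), or $T_{m}$ in case (ii), has norm at most $CR^{\alpha }$. We bound these norms from below.

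\emph{The circles.} Let $\Pi =\{v\in \Cn:v\cdot e_{1}\in \R\}$, a real hyperplane. Let $\{v_{j}\}$ be a maximal $\sqrt{R}$-separated subset of
\begin{equation*}
\Omega =\{v\in \Pi :|v-3Re_{1}|\leq R\}.
\end{equation*}
It has $O(R^{n-1/2})$ elements. Consider the circles
\begin{equation*}
\gamma _{j}(\phi )=(e^{i\phi }-1)v_{j},
\end{equation*}
and let $\Gamma _{j}$ be the arc $|\phi -\pi |\leq 1$. If $z\in \Gamma _{j}$, then $v_{j}=-\overline{z}_{1}z/(2\re z_{1})$. This expression is Lipschitz, uniformly in $R$, on the convex set $\{|z|\leq 8R,\ \re z_{1}\leq -2R\}$, which contains all the arcs. So the arcs are separated:
\begin{equation}
\dist (\Gamma _{i},\Gamma _{j})\geq c|v_{i}-v_{j}|.  \label{separated}
\end{equation}

Near the origin, on the other hand, the circles pile up. Put $\delta =\frac{1}{5}R^{-1/4}$ and
\begin{equation*}
\Omega ^{\prime }=\{v\in \Pi :|v-3Re_{1}|\leq R/2\},\qquad E=\{z:\dist (z,i\delta \Omega ^{\prime })\leq \sqrt{R}/3\}.
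\end{equation*}
Then $|E|$ is comparable to $R^{\frac{3}{4}(2n-1)+\frac{1}{2}}=R^{\frac{3n}{2}-\frac{1}{4}}$. Let $z\in E$, and choose $v\in \Omega ^{\prime }$ with $|z-i\delta v|\leq \sqrt{R}/3$. Suppose that $|v_{j}-rv|\leq \sqrt{R}/(3\delta )$ for some $r\in \lbrack 1,\frac{11}{10}]$. Then
\begin{equation*}
|\gamma _{j}(\delta /r)-z|\leq \tfrac{1}{2}\delta ^{2}|v_{j}|+\delta |v_{j}-rv|+\tfrac{1}{3}\sqrt{R}\leq \sqrt{R}.
\end{equation*}
The condition on $v_{j}$ describes a tube in $\Omega $ of length comparable to $R$ and radius comparable to $R^{3/4}$. This tube contains at least $cR^{1/2}R^{(2n-2)/4}=cR^{n/2}$ of the points $v_{j}$. Thus
\begin{equation}
\#\{j:\dist (z,\gamma _{j})\leq \sqrt{R}\}\geq cR^{n/2},\qquad z\in E.  \label{count}
\end{equation}

\emph{The eigenfunctions.} Let $k_{j}$ be the integer part of $|v_{j}|/2$. Choose pairwise distinct $\lambda _{j}>0$ with $|(2k_{j}+n)\lambda _{j}-1|\leq R^{-2}$. Then $\frac{1}{5R}\leq \lambda _{j}\leq \frac{1}{R}$, and therefore
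\begin{equation}
m\big(\tau +(2l+n)\lambda _{j}\big)=
\begin{cases}
1, & l=k_{j},\\
0, & l\neq k_{j},
\end{cases}
\qquad \text{for }0\leq \tau \leq \frac{1}{40R}.  \label{select}
\end{equation}
Fix $j$, and write $v$, $k$, $\lambda $ for $v_{j}$, $k_{j}$, $\lambda _{j}$. By (\ref{twisted}), the function
\begin{equation*}
\Phi _{l}(z)=\frac{1}{l!}\Big(\frac{\lambda }{2}z\cdot \overline{v}\Big)^{l}e^{-\lambda (|z|^{2}+|v|^{2})/4}
\end{equation*}
satisfies $L_{\lambda }\Phi _{l}=(2l+n)\lambda \Phi _{l}$. Moreover
\begin{equation}
\Big|\sum_{l=0}^{\infty }e^{-il\phi }\Phi _{l}(z)\Big|=e^{-\lambda |z-e^{i\phi }v|^{2}/4}.  \label{coherent}
\end{equation}
The twisted translation $\mathcal{T}F(z)=e^{-\frac{i}{2}\lambda \im (v\cdot \overline{z})}F(z+v)$ commutes with $L_{\lambda }$. Define
\begin{equation*}
A_{j}=\sqrt{R}\,\mathcal{T}\int_{\pi -1}^{\pi +1}\sum_{l=0}^{\infty }e^{i(k-l)\phi }\Phi _{l}\,d\phi ,\qquad B_{j}=2\sqrt{R}\,\mathcal{T}\Phi _{k}.
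\end{equation*}
These are Schwartz functions, and $m(L_{\lambda _{j}})A_{j}=B_{j}$ by (\ref{select}).

By (\ref{coherent}), $|A_{j}(z)|\leq Ce^{-c\dist (z,\Gamma _{j})^{2}/R}$. Together with (\ref{separated}) this gives $\sum_{j}|A_{j}|^{2}\leq C$. It also gives $\Vert A_{j}\Vert _{2}^{2}\leq CR^{n+1/2}$, so that $\sum_{j}\Vert A_{j}\Vert _{2}^{2}\leq CR^{2n}$. Hence
\begin{equation}
\Big\Vert \Big(\sum_{j}|A_{j}|^{2}\Big)^{1/2}\Big\Vert _{q}\leq CR^{2n/q}.  \label{input}
\end{equation}
Next let $z=e^{i\phi }(v+w)$ with $|w|\leq \sqrt{R}$. Put $\kappa =\lambda |v|^{2}/2=k+O(1)$ and $\omega =w\cdot \overline{v}/|v|^{2}=O(R^{-1/2})$. By Stirling's formula,
\begin{equation*}
|\Phi _{k}(z)|=\frac{\kappa ^{k}e^{-\kappa }}{k!}\,|1+\omega |^{k}e^{-\kappa \re \omega -\lambda |w|^{2}/4}\geq cR^{-1/2}.
\end{equation*}
So $|B_{j}|\geq c$ within distance $\sqrt{R}$ of the whole circle $\gamma _{j}$. By (\ref{count}),
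\begin{equation}
\Big(\sum_{j}|B_{j}|^{2}\Big)^{1/2}\geq cR^{n/4}\qquad \text{on }E.  \label{output}
\end{equation}

\emph{The test functions.} For signs $\epsilon _{j}=\pm 1$ put
\begin{equation*}
g(z,t)=h_{M}(t)\sum_{j}\epsilon _{j}e^{-i\lambda _{j}t}A_{j}(z).
\end{equation*}
We let $M\rightarrow \infty $ with $R$ fixed. For large $M$ the functions $h_{M}e^{-i\lambda _{j}t}$ are orthonormal, so $\Vert g\Vert _{(q,2)}\leq CR^{2n/q}$ by (\ref{input}). By (\ref{rep}) and Corollary \ref{test},
\begin{equation*}
m(\LL)g-h_{M}\sum_{j}\epsilon _{j}e^{-i\lambda _{j}t}B_{j}\longrightarrow 0\qquad \text{in }L^{(q,2)}.
\end{equation*}
In case (i) we conclude from (\ref{output}) that
\begin{equation}
R^{n/4}|E|^{1/q}\leq CR^{\alpha }R^{2n/q}.  \label{final}
\end{equation}

In case (ii), note that $E$ is comparable to a rectangular box all of whose sides are at least $c\sqrt{R}$. So there is $F\in \mathscr{S}(\Cn)$ with $|F|\geq 1$ on $E$, with $\Vert F\Vert _{p_{1}}\leq C|E|^{1/p_{1}}$, and with $\widehat{F}$ supported in $|\xi |^{2}\leq \frac{1}{40R}$. Put $f(z,t)=h_{M}(t)F(z)$. We use (\ref{rep}) and Corollary \ref{test}, with $\lambda =0$ for $f$. Since $L_{0}=-\Delta $, (\ref{select}) shows that
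\begin{equation*}
T_{m}(f,g)-h_{M}^{2}\,F\sum_{j}\epsilon _{j}e^{-i\lambda _{j}t}B_{j}\longrightarrow 0\qquad \text{in }L^{(p,1)}.
\end{equation*}
Average over the signs. Since $p\geq 1$, the inequalities of Minkowski and Khintchine give
\begin{equation*}
cR^{n/4}|E|^{1/p}\leq \Big\Vert F\Big(\sum_{j}|B_{j}|^{2}\Big)^{1/2}\Big\Vert _{p}\leq CR^{\alpha }|E|^{1/p_{1}}R^{2n/q}.
\end{equation*}
This is again (\ref{final}).

Finally, let $R\rightarrow \infty $ in (\ref{final}). We obtain
\begin{equation*}
\alpha \geq \frac{n}{4}+\frac{1}{q}\Big(\frac{3n}{2}-\frac{1}{4}-2n\Big)=\frac{1}{4}\Big(n-\frac{d}{q}\Big).\qedhere
\end{equation*}
\end{proof}

\section*{Appendix: vector-valued local smoothing}

We deduce Lemma \ref{vector} from Theorem A. Let $p=p_{\ast }$, and identify $\R^{d}$ with $\Cn\times \R$. Suppose that $\widehat{g}$ is supported in $\frac{1}{2}\leq |\xi |\leq 4$. Rescaling Theorem A and summing over dyadic time intervals, we get for $T^{\prime }\geq 1$
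\begin{equation}
\frac{1}{T^{\prime }}\int_{-T^{\prime }}^{T^{\prime }}\big\Vert e^{-iu\sqrt{-\Delta }}g\big\Vert _{L^{p}(\R^{d})}^{p}\,du\leq C_{\eps }(T^{\prime })^{\eps }\Vert g\Vert _{p}^{p}.  \tag{A.1}\label{wave}
\end{equation}
Here the times $|u|\leq 1$ are trivial, and negative times are handled by complex conjugation.

Take finitely many $\nu _{j}\in \lbrack 1,2]$, and functions $F_{j}\in \mathscr{S}(\Cn)$ with Fourier support in the unit ball. For $M\geq 1$ and signs $\epsilon _{j}$, apply (\ref{wave}) with $T^{\prime }=2T^{2}$ and $u=2T\sigma $ to
\begin{equation*}
g(z,t)=h(t/M)\sum_{j}\epsilon _{j}e^{i\nu _{j}t}F_{j}(T^{-1/2}z).
\end{equation*}
Put $\omega _{j}(\xi )=2T\big((\nu _{j}^{2}+|\xi |^{2}/T)^{1/2}-\nu _{j}\big)$. On the annulus the wave propagator acts as convolution with a Schwartz function. So, as in Corollary \ref{test}, the function $e^{-iu\sqrt{-\Delta }}g$ equals
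\begin{equation*}
h(t/M)\sum_{j}\epsilon _{j}e^{i\nu _{j}(t-u)}\big(e^{-i\sigma \omega _{j}(D)}F_{j}\big)(T^{-1/2}z),
\end{equation*}
up to an error whose $L^{p}$ norm is $o(M^{1/p})$ as $M\rightarrow \infty $, uniformly for $|\sigma |\leq T$. Average over the signs, use Khintchine's inequality on both sides, divide by $MT^{n}$, and let $M\rightarrow \infty $. This gives
\begin{equation}
\frac{1}{T}\int_{-T}^{T}\Big\Vert \Big(\sum_{j}|e^{-i\sigma \omega _{j}(D)}F_{j}|^{2}\Big)^{1/2}\Big\Vert _{p}^{p}\,d\sigma \leq C_{\eps }T^{\eps }\Big\Vert \Big(\sum_{j}|F_{j}|^{2}\Big)^{1/2}\Big\Vert _{p}^{p}.  \tag{A.2}\label{finite}
\end{equation}

Now choose a measurable $\widetilde{\nu }:I\rightarrow \lbrack 1,2]$ with finitely many values and $|\nu -\widetilde{\nu }|\leq 1/T$. Let $\omega _{\lambda }$ be the symbol above with $\widetilde{\nu }(\lambda )$ in place of $\nu _{j}$. Take an orthonormal basis of $\HH$ each of whose elements is supported in one level set of $\widetilde{\nu }$. By density, (\ref{finite}) holds for $(e^{-i\sigma \omega _{\lambda }(D)}F_{\lambda })_{\lambda \in I}$ whenever $F\in L^{p}(\HH)$ has Fourier support in $|\xi |\leq \frac{1}{2}$. Taylor's formula gives
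\begin{equation*}
\omega _{\lambda }(\xi )=\frac{|\xi |^{2}}{\nu (\lambda )}+\frac{r_{\lambda }(\xi )}{T},
\end{equation*}
where $r_{\lambda }$ and each of its derivatives are bounded on the unit ball, uniformly in $\lambda $ and $T$. For $|\sigma |\leq T$ the multipliers $e^{i\sigma r_{\lambda }/T}$, cut off smoothly to that ball, have kernels bounded by $C(1+|z|)^{-2n-1}$. They therefore act boundedly on $L^{p}(\HH)$, and we may replace $e^{-i\sigma \omega _{\lambda }(D)}$ by $e^{i\sigma \Delta /\nu (\lambda )}$. By parabolic rescaling we conclude that
\begin{equation}
\Big(\frac{1}{T}\int_{-T}^{T}\Vert V_{\sigma }F\Vert _{L^{p}(\HH)}^{p}\,d\sigma \Big)^{1/p}\leq C_{\eps }(TN)^{\eps }\Vert F\Vert _{L^{p}(\HH)}  \tag{A.3}\label{band}
\end{equation}
whenever $N\geq 1$ and $F$ has Fourier support in $|\xi |\leq N$.

For general $F$, take a smooth dyadic decomposition $F=\sum_{l\geq 0}F^{(l)}$. Here $F^{(0)}$ has frequencies $|\xi |\leq 2\Lambda $, and for $l\geq 1$ the frequencies of $F^{(l)}$ are comparable to $2^{l}\Lambda $. By Young's inequality,
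\begin{equation*}
\Vert F^{(0)}\Vert _{L^{p}(\HH)}\leq C\Vert F\Vert _{L^{p}(\HH)},\qquad \Vert F^{(l)}\Vert _{L^{p}(\HH)}\leq C(2^{l}\Lambda )^{-2}\Vert \Delta F\Vert _{L^{p}(\HH)}.
\end{equation*}
Summing (\ref{band}) over $l$, with $\eps <1$, proves Lemma \ref{vector}.

\end{document}
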